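\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{prob}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\wN}{\widetilde{\mathcal N}}
\newcommand{\om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\lec}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The regularity problem without corkscrews]{The regularity problem without corkscrews, and a testing condition for rough operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

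\begin{abstract}
Let $\om\subset\R^{n+1}$, $n\ge2$, be an open set with $n$-AD-regular boundary, and let $1<p<\infty$. We prove that, for the Laplacian, the regularity problem with data in the Haj\l asz space $\dot W^{1,p}$ is solvable if and only if the Dirichlet problem is solvable in $L^{p'}$. No corkscrew condition, connectedness or rectifiability is assumed. When $\partial\om$ is uniformly rectifiable, we characterize solvability for every real elliptic operator with bounded measurable coefficients: it is equivalent to solvability of the adjoint Dirichlet problem together with an $L^1$ testing condition on the coordinate functions. An example in the half-space, with continuous coefficients, shows that the testing condition cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the duality between the Dirichlet problem $(D_{p'})$ and the regularity problem $(R_p)$. Mourgoglou and Tolsa \cite[Theorem 1.2]{MT} proved that $(D_{p'})$ implies $(R_p)$ for the Laplacian in bounded corkscrew domains with AD-regular boundary, for $1<p<2+\ve_0$. With Poggi \cite{MPT}, they reached all $1<p<\infty$, and also Dahlberg--Kenig--Pipher operators in corkscrew domains with uniformly rectifiable boundary. These results leave the following questions.

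\begin{prob}
For the Laplacian, does $(D_{p'})$ imply $(R_p)$ in every open set with AD-regular boundary? For an arbitrary real elliptic operator, what must be added to the adjoint Dirichlet problem in order to obtain $(R_p)$?
\end{prob}

We answer the first question affirmatively, and we settle the second when the boundary is uniformly rectifiable.

Throughout, $\om\subset\R^{n+1}$, $n\geq 2$, is open and $E=\partial\om$ is $n$-AD-regular. This means that $\sigma=\HH^n|_E$ satisfies $\sigma(B(\xi,r))\approx r^n$ for $\xi\in E$ and $0<r\le\diam E$. As in \cite{MPT}, we always assume that \emph{$\om$ is bounded or $E$ is unbounded}. In the remaining case the homogeneous estimate \eqref{R} below already fails outside a ball. We write $\delta(X)=\dist(X,E)$. The set $\om$ has \emph{corkscrews} if, for all $\xi$ and $r$ as above, $\om\cap B(\xi,r)$ contains a ball of radius $cr$.

Let $L=-\dv A\nabla$, where $A$ is real, bounded, measurable and uniformly elliptic, and let $L^*=-\dv A^T\nabla$. For $\xi\in E$ put $\gamma(\xi)=\{X\in\om:|X-\xi|<3\delta(X)\}$ and
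$$\NN u(\xi)=\sup_{\gamma(\xi)}|u|,\qquad \wN u(\xi)=\sup_{X\in\gamma(\xi)}\Big(\fint_{B(X,\delta(X)/4)}|u|^2\Big)^{1/2},$$
with $\sup\varnothing=0$. The $L^p$ norms of these functions do not depend on the aperture, up to constants, and for harmonic $u$ one may replace $\wN(\nabla u)$ by $\NN(\nabla u)$. A function $g\geq0$ is a \emph{Haj\l asz gradient} of $f$ if $|f(x)-f(y)|\le|x-y|(g(x)+g(y))$ for $\sigma$-a.e.\ $x,y$. The seminorm $\|f\|_{\dot W^{1,p}}$ is the infimum of $\|g\|_{L^p(\sigma)}$ over such $g$.

\begin{itemize}
\item $(D^{L^*}_{p'})$ is solvable if $\|\NN w\|_{L^{p'}(\sigma)}\lec\|\varphi\|_{L^{p'}(\sigma)}$ whenever $w$ solves the Dirichlet problem for $L^*$ with data $\varphi\in C_c(E)$.
\item $(R^L_p)$ is solvable if, for every compactly supported Lipschitz function $f$ on $E$, the solution $u$ of the Dirichlet problem for $L$ with data $f$ satisfies
\begin{equation}\label{R}
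\|\wN(\nabla u)\|_{L^p(\sigma)}\lec\|f\|_{\dot W^{1,p}}.
\end{equation}
\end{itemize}
We drop the superscripts when $L=-\Delta$.

\begin{theorem}\label{thm1}
Let $\om$ be an open set with $n$-AD-regular boundary and let $1<p<\infty$. Then $(R_p)$ is solvable if and only if $(D_{p'})$ is solvable.
\end{theorem}

Fix a Lipschitz function $\chi$ with $1_{B(0,1)}\le\chi\le1_{B(0,2)}$. We say that $L$ satisfies the \emph{testing condition} if there is $M$ such that, for all $\xi\in E$, $r>0$ and $1\le j\le n+1$, the solution $u$ with data $(X_j-\xi_j)\chi((X-\xi)/r)$ satisfies
\begin{equation}\label{T}\tag{T}
\fint_{B(\xi,r)}\wN(\nabla u)\,d\sigma\le M.
\end{equation}

\begin{theorem}\label{thm2}
Let $\om$ be an open set with uniformly $n$-rectifiable boundary, let $L$ be any operator as above, and let $1<p<\infty$. Then $(R_p^L)$ is solvable if and only if $(D^{L^*}_{p'})$ is solvable and \eqref{T} holds.
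\end{theorem}

The proof shows that \eqref{T} is not needed when the coordinate functions are solutions. This gives a class of operators, containing the Laplacian, with no regularity at all.

\begin{corollary}\label{cor}
Suppose that the columns of $A$ are divergence free. If $E$ is uniformly $n$-rectifiable, then $(R^L_p)\Leftrightarrow(D^{L^*}_{p'})$ for $1<p<\infty$. If $\om=\R^{n+1}_+$, then $(R^L_p)$ is solvable for all $1<p<\infty$.
\end{corollary}

\begin{theorem}\label{thm3}
For every $\ve>0$ there is a function $a(x,t)$, smooth in $\R^{n+1}_+$ and continuous in its closure, with $|a-1|+t|\nabla a|\le\ve$ and the following property. For $A=\operatorname{diag}(a,1,\dots,1)$, the problem $(D^{L^*}_{p'})$ is solvable for all $1<p<\infty$, but \eqref{T} fails. Hence $(R^L_p)$ is solvable for no $p$.
\end{theorem}

We comment on the scope of these results.
\begin{itemize}
\item[(i)] The constants in \eqref{R} depend only on $n$, $p$, ellipticity, and the constants in the hypotheses.
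\item[(ii)] In \cite{MT}, corkscrews ensure that $(D_{p'})$ forces $E$ to be uniformly rectifiable. Without them this is false. One may take for $\om$ a sparse union of Whitney balls accumulating at every point of a purely unrectifiable AD-regular set; compare \cite[Appendix A]{AHMMT}.
\item[(iii)] If $\om$ is a bounded domain whose boundary is uniformly rectifiable and supports a weak $(1,p)$-Poincar\'e inequality, then \cite[Lemma 1.3]{MT} lets us replace $\|f\|_{\dot W^{1,p}}$ by $\|\nabla_tf\|_{L^p(\sigma)}$ in Theorems \ref{thm1} and \ref{thm2}.
\item[(iv)] We do not prove that rectifiability is necessary in Theorem \ref{thm2}, and by (ii) it is not in general. Merlo \cite{Me} reports joint work with Mourgoglou in which uniform rectifiability is deduced from the regularity problem for arbitrary $L$. Granting this for corkscrew domains, Theorem \ref{thm2} characterizes $(R^L_p)$ there completely. We do not use that work.
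\end{itemize}

In Lipschitz domains, $(R_p)$ for the Laplacian goes back to Jerison and Kenig, Verchota, and Dahlberg and Kenig; see \cite{Ke}. Kenig and Pipher \cite{KP} proved $(R^L_p)\Rightarrow(D^{L^*}_{p'})$ in the ball, and Shen \cite{Sh} proved the converse in Lipschitz domains provided that $(R^L_q)$ holds for some $q>1$. The converse is also known for transversally independent coefficients \cite{HKMP} and for Dahlberg--Kenig--Pipher operators \cite{DHP,F,MPT}. Extrapolation in corkscrew domains is studied in \cite{GMT}. Gallegos \cite{G} showed that the converse fails for an operator in the complement of the four-corner Cantor set. For Lipschitz boundaries the question is listed as open in \cite{MPT}, and we know of no earlier example with a flat boundary. The local $T1$ theorem of \cite{MPT} characterizes $(D^{L^*}_{p'})$, and so is different from Theorem \ref{thm2}.

Our starting point is the almost harmonic extension of \cite{MT}. We call a Lipschitz function \emph{tame} if it is within $O(\delta)$ of a function that solves the equation outside a Carleson family of Whitney cubes. A variant of the Poisson estimate of \cite{MPT} shows that $(R_p^L)$ holds if $(D^{L^*}_{p'})$ does and all Lipschitz functions are tame. The main new step is that, in the half-space, it suffices that the coordinate functions be tame. We cancel the boundary flux of the corresponding solutions against that of the Green function, and write the remainder using a stream function, as with flux correctors in homogenization \cite{JKO}. This gives a one-sided Rellich inequality at the $L^1$ level, in the spirit of \cite{G}. Tameness does not depend on $p$ and can be checked on big pieces. So it passes to uniformly rectifiable boundaries and, for the Laplacian, to sets without corkscrews, where we compare $\om$ with auxiliary corkscrew sets.

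Section \ref{s2} contains preliminaries and Section \ref{s3} develops tame functions. Sections \ref{s4} and \ref{s5} treat the half-space and uniformly rectifiable boundaries, and Section \ref{s6} removes the corkscrew condition. Section \ref{s7} proves the converse implication and completes the proofs of the positive results. Section \ref{s8} gives the counterexample.

\section{Preliminaries}\label{s2}

We denote by $\M$ the uncentered Hardy--Littlewood maximal operator on $(E,\sigma)$.

\subsection{Whitney cubes and thin sets}
The Whitney cubes of $\om$ are the maximal closed dyadic cubes $W\subset\om$ with $\dist(W,E)\ge50\diam W$. Let $x_W$ be the center of $W$, let $\delta_W=\delta(x_W)$, and let $\xi_W\in E$ be nearest to $x_W$. Set
$$B_W=B(x_W,\delta_W/2),\quad \Delta_W=E\cap B(\xi_W,\delta_W),\quad \Delta^*_W=E\cap B(x_W,4\delta_W).$$
Since $\delta\le\diam E$ in $\om$, we have $\sigma(\Delta_W)\approx\delta_W^n$. We write $W\sim W'$, and call the cubes neighbors, if $B_W\cap B_{W'}\neq\varnothing$. We fix a smooth partition of unity $\{\varphi_W\}$ with $\varphi_W$ supported in $2W$ and $|\nabla\varphi_W|\lec\delta_W^{-1}$.

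A family $\mathcal F$ of Whitney cubes is \emph{$M$-Carleson} if $\sum_{W\in\mathcal F,\,x_W\in B(\xi,r)}\delta_W^n\le Mr^n$ for all $\xi\in E$ and $r>0$. Adding all neighbors changes $M$ by a bounded factor. Carleson's embedding theorem gives
\begin{equation}\label{emb}
\sum_{W\in\mathcal F}\delta_W^n\inf_{\Delta_W}\Phi\lec M\int\Phi\,d\sigma\qquad(\Phi\ge0).
\end{equation}
A set $\Sigma\subset\om$ is \emph{$M$-thin} if the cubes meeting it form an $M$-Carleson family. The closure in $\om$ of a thin set is thin. If $\Sigma$ also lies in another open set $\om'$ and $\dist(\cdot,\partial\om')\approx\delta$ on $\Sigma$, then $\Sigma$ is thin for $\om$ if and only if it is thin for $\om'$.

\begin{lemma}\label{thin}
The following sets are thin:
\begin{itemize}
\item[(a)] $\{X\in\om:d(X)/C\le\delta(X)\le d(X)\}$, where $d\ge0$ is $\frac14$-Lipschitz;
\item[(b)] $\Gamma\cap\om$, where $\Gamma$ is $n$-AD-regular and $\delta\lec\diam\Gamma$ on $\Gamma\cap\om$.
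\end{itemize}
\end{lemma}

\begin{proof}
If $W$ meets the set in (a), then $d\approx\delta_W$ on $\Delta_W$, so these sets $\Delta_W$ have bounded overlap. In (b), $\delta_W^n\lec\HH^n(\Gamma\cap2W)$, and the cubes $2W$ have bounded overlap.
\end{proof}

\subsection{Elliptic estimates}
A \emph{solution} is a weak solution of $Lu=0$, unless we say otherwise. We write $\omega^X$ for the elliptic measure of the \emph{adjoint} $L^*$, and $G$ for the Green function, so that $G(\cdot,Y)$ is a solution away from $Y$. The space $Y_0^{1,2}(\om)$ is the completion of $C_c^\infty(\om)$ under $\|\nabla\cdot\|_2$.

Besides the inequalities of Caccioppoli, Moser and Harnack, we use the following standard facts, which need no corkscrews (see \cite{HKM} and \cite[Section 2]{AGMT}). All boundary points are regular, Hardy's inequality $\|w/\delta\|_2\lec\|\nabla w\|_2$ holds in $Y_0^{1,2}(\om)$, and $G(X,Y)\lec|X-Y|^{1-n}$. Let $\xi\in E$, $r>0$ and $X\in\om\cap B(\xi,r)$. If $u$ is a solution for $L$ or $L^*$ in $\om\cap B(\xi,2r)$ that vanishes on $E\cap B(\xi,2r)$, then
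\begin{equation}\label{hol}
|u(X)|\lec(\delta(X)/r)^\alpha\sup_{\om\cap B(\xi,2r)}|u|.
\end{equation}
Moreover,
\begin{equation}\label{bou}
\omega^X(B(\xi,2r))\gtrsim1,
\end{equation}
and, for $Y\in\om\setminus B(\xi,4r)$,
\begin{equation}\label{cfms}
\begin{split}
\sup_{\om\cap B(\xi,r)}G(\cdot,Y)&\lec r^{1-n}\omega^Y(B(\xi,4r)),\\
\omega^Y(B(\xi,r))&\lec r^{n-1}\sup_{\om\cap B(\xi,4r)}G(\cdot,Y).
\end{split}
\end{equation}

Suppose that $w\in Y^{1,2}_0(\om)$ solves $L^*w=\rho$ with $|\rho|\le1_{B_W}$. The bound on $G$ gives $|w|\lec\delta_W^2$. By \eqref{bou} and the maximum principle,
\begin{equation}\label{pot}
|w(Y)|\lec\delta_W^2\,\omega^Y(\Delta_W^*)\qquad(Y\in\om).
\end{equation}
Each $X\in\om$ belongs to $\gamma(\xi)$ for a set of points $\xi$ of measure $\gtrsim\delta(X)^n$. Hence $(D^{L^*}_{p'})$ implies
\begin{equation}\label{rh}
\Big\|\frac{d\omega^X}{d\sigma}\Big\|_{L^p(\sigma)}\lec\delta(X)^{-n/p'},\qquad \omega^X(Z)\lec\Big(\frac{\sigma(Z)}{\delta(X)^n}\Big)^{1/p'}\quad(Z\subset E).
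\end{equation}

\begin{lemma}\label{osc}
Let $u$ be the solution with compactly supported Lipschitz data $f$. Let $\xi\in E$ and $r\lec\diam E$, and suppose that $f=F$ on $E\cap B(\xi,2r)$, where $F$ is $\ell$-Lipschitz. Then
$$\sup_{\om\cap B(\xi,r)}|u-F|\lec \ell r+r^{1-n}\int_{B(\xi,7r)}\wN(\nabla u)\,d\sigma.$$
\end{lemma}

\begin{proof}
Let $B=B(\xi,2r)$ and extend $u-F$ by zero outside $\om$. It vanishes on $E\cap B$, which has $n$-dimensional Hausdorff content $\gtrsim r^n$. So Maz'ya's inequality gives $\int_B|u-F|\lec r\int_{B\cap\om}|\nabla(u-F)|$; see the proof of \cite[Lemma A.1]{MT}. Also,
$$\int_{B\cap\om}|\nabla u|\lec\sum_{W\cap B\ne\varnothing}\delta_W\int_{\Delta_W}\wN(\nabla u)\,d\sigma\lec r\int_{B(\xi,7r)}\wN(\nabla u)\,d\sigma.$$
Now apply Moser's estimate to the subsolutions $(\pm(u-F(\xi))-2\ell r)_+$, extended by zero.
\end{proof}

\subsection{Comparing two elliptic measures}
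Let $\om'$ be another open set with $n$-AD-regular boundary $E'$, and let $L'=-\dv A'\nabla$ be an operator on it. Define $\delta'$ and $\omega'$ accordingly. We call $Y\in\om'$ \emph{good}, with constants $\Lambda,\ve,c$, if $\omega'^{\,Y}(Z)\ge c$ for every relatively open $Z\subset E'$ such that
$$\HH^n\big(E'\cap B(Y,\Lambda\delta'(Y))\setminus Z\big)\le\ve\,\delta'(Y)^n.$$
If all points are good with uniform constants, then we may take $\Lambda=10$: move $Y$ towards a nearest boundary point and use Harnack's inequality.

In that case $\omega'$ is weak-$A_\infty$, and the $L^{q'}$ Dirichlet problem for $L'^*$ is solvable for some $1<q<\infty$. We use this in two situations. For the Laplacian it is the criterion of Bennewitz and Lewis \cite{BL}; see also \cite{HL}. For Lipschitz graph domains it is the usual characterization of $A_\infty$ for doubling measures \cite{Ke}.

\begin{lemma}\label{transfer}
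Suppose that $(D^{L^*}_{p'})$ is solvable in $\om$. Let $D\subset\om\cap\om'$ be open, with $A'=A$ and $\delta/2\le\delta'\le2\delta$ in $D$. If all points of $\om'\setminus D$ are good with uniform constants, then so are all points of $\om'$.
\end{lemma}

\begin{proof}
Let $\Lambda,\ve,c$ be the constants for $\om'\setminus D$. Take $X\in D$, $s=\delta(X)$ and $B=B(X,2s)$. Suppose that $E'\setminus Z$ has measure at most $\ve_1s^n$ in $B(X,(5\Lambda+5)\delta'(X))$, and put $w(Y)=\omega'^{\,Y}(Z)$.

Call $Y\in\partial D\cap \overline B$ exceptional if the lower limit of $w$ at $Y$ is less than $c$. If an exceptional point $Y$ lies in $E'$, then $Y\in E\setminus Z$. Otherwise $\delta(Y)\le2\delta'(Y)$, and $E'\setminus Z$ has measure larger than $\ve\delta'(Y)^n$ in $B(Y,\Lambda\delta'(Y))$. By Vitali's lemma and the definition of $\HH^n$, the exceptional points are therefore covered by balls $B(z_i,s_i)$ with $z_i\in E$ and $\sum s_i^n\lec\ve_1s^n$. Let $Z_1=E\cap\bigcup B(z_i,2s_i)$. By \eqref{bou}, $\omega^Y(Z_1)\ge c_1$ in $\om\cap\bigcup B(z_i,s_i)$.

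Let $b$ solve $L^*b=0$ in $\om\cap B$ with data $(2|Y-X|/s-3)_+$. Then $0\le b\le1$, and $b=1$ on $\partial B$. Applying \eqref{hol} at a point of $E$ nearest to $X$, and then Harnack's inequality to $1-b$, we get $b(X)\le1-c_2$. The maximum principle in $D\cap B$ gives
$$w(X)/c+\omega^X(Z_1)/c_1+b(X)\ge1.$$
By \eqref{rh}, $\omega^X(Z_1)\lec\ve_1^{1/p'}$. So $w(X)\ge cc_2/2$ if $\ve_1$ is small.
\end{proof}

\section{Almost $L$-harmonic extensions}\label{s3}

\begin{definition}
A Lipschitz function $F$ on $\R^{n+1}$ is \emph{$M$-tame on} an open set $O\subset\om$ if there are an $M$-thin, relatively closed set $\Sigma\subset O$ and a solution $v$ in $O\setminus\Sigma$ with $|v-F|\le M\delta$. It is \emph{tame} if, for some $M$, it is $M$-tame on every bounded open $O\subset\om$.
\end{definition}

Linear combinations of tame functions are tame. Suppose that a tame function $F$ vanishes outside a ball centered on $E$. Adding the sphere to $\Sigma$, we may then assume that $v$ is defined in all of $\om\setminus\Sigma$ and vanishes outside that ball.

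\subsection{Gluing}
For a $\frac14$-Lipschitz function $d\ge0$ and $R>0$, let
$$O(d,R)=\{X\in\om:d(X)<\delta(X)<R\}.$$
By Lemma \ref{thin}(a), $\om\cap\partial O(d,R)$ is thin.

\begin{lemma}\label{glue}
Let $O_i=O(d_i,R_i)$ satisfy $\diam O_i\lec R_i$ and
\begin{equation}\label{pack}
\sum_{i:\ \overline{O_i}\cap\om\cap B(\xi,r)\ne\varnothing}\min(R_i,r)^n\lec r^n\qquad(\xi\in E,\ r>0).
\end{equation}
If $O\subset\om$ is open, $O\setminus\bigcup O_i$ is thin, and $F$ is $M$-tame on each $O_i$, then $F$ is $C(M)$-tame on $O$.
\end{lemma}

\begin{proof}
Let $\Sigma_i$ and $v_i$ correspond to $O_i$. The cubes that meet $\Sigma_i\cup\partial O_i$ and are centered in $B(\xi,r)$ satisfy $\sum\delta_W^n\lec\min(R_i,r)^n$. By \eqref{pack}, the closure $\Sigma$ in $\om$ of $(O\setminus\bigcup O_i)\cup\bigcup_i(\Sigma_i\cup(\om\cap\partial O_i))$ is thin. Each component of $O\setminus\Sigma$ lies in some $O_i\setminus\Sigma_i$, and we put $v=v_i$ on it.
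\end{proof}

\begin{lemma}\label{big}
Suppose that for each $X\in\om$ there is a compact set $K\subset E\cap B(X,3\delta(X))$ with $\sigma(K)\ge c\,\delta(X)^n$ such that $F$ is $M$-tame on
$$O_X=O\big(\dist(\cdot,K)/10,\ 2\delta(X)\big).$$
Then $F$ is tame, with a constant depending only on $c$, $M$, $n$ and AD-regularity.
\end{lemma}

\begin{proof}
Let $O\subset\om$ be bounded and open. Choose $X_i\in O\setminus\bigcup_{j<i}O_{X_j}$ with $\delta(X_i)$ larger than half the supremum of $\delta$ on this set, and let $K_i$ correspond to $X_i$. Since $B(X,\delta(X)/2)\subset O_X$, either the process stops or $\delta(X_i)\to0$. In both cases the sets $O_{X_i}$ cover $O$.

If $i<j$, then $\delta(X_j)<2\delta(X_i)$ and $X_j\notin O_{X_i}$. So $\dist(X_j,K_i)\ge10\delta(X_j)$, and hence $\dist(K_i,K_j)\ge7\delta(X_j)$. If $\overline{O_{X_i}}\cap\om$ meets $B(\xi,r)$, then $K_i$ meets $B(\xi,11r)$. At most one such $i$ has $\delta(X_i)>4r$. For the others, the sets $K_i$ are disjoint subsets of $B(\xi,35r)$. This proves \eqref{pack}, and Lemma \ref{glue} applies.
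\end{proof}

\begin{lemma}\label{test}
If \eqref{T} holds, then the coordinate functions are tame.
\end{lemma}

\begin{proof}
Given $X\in\om$, let $\xi\in E$ be a nearest point, let $r=200\delta(X)$, and let $u$ be as in \eqref{T}. Set
$$K=\big\{z\in E:|z-\xi|\le\delta(X),\ \M\big(1_{B(\xi,r)}\wN(\nabla u)\big)(z)\le C\big\}.$$
For large $C$, the weak $(1,1)$ inequality gives $\sigma(K)\gtrsim\delta(X)^n$. Each $Y\in O_X$ lies in a ball $B(z,10\delta(Y))$ with $z\in K$. Lemma \ref{osc} for this ball gives $|u(Y)+\xi_j-Y_j|\lec\delta(Y)$. Now apply Lemma \ref{big}.
\end{proof}

\subsection{From tameness to the regularity problem}
In this subsection we assume that $(D^{L^*}_{p'})$ is solvable. The next lemma is a version of the Poisson regularity estimate of \cite{MPT} that needs no corkscrews.

\begin{lemma}\label{corr}
Let $F$ be Lipschitz with compact support, and let $u$ be the solution with data $F|_E$. For each $W$ let $u_W$ be a solution in $B_W$. Assume that $\sup_W\delta_W^{-1}\sup_{B_W}|u_W-F|<\infty$, and that $u_W=0$ when $x_W$ is outside a bounded set. Put
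$$a_W=\max_{W'\sim W}\ \delta_W^{-1}\sup_{B_W\cap B_{W'}}|u_W-u_{W'}|,\qquad\mathfrak a=\sum_Wa_W1_{\Delta_W}.$$
Then there is a function $\Theta$ with $\|\Theta\|_{L^p(\sigma)}\lec\|\mathfrak a\|_{L^p(\sigma)}$ such that
$$\fint_{B_W}|u-u_W|\lec\delta_W\inf_{\Delta^*_W}\Theta\qquad\text{for all }W.$$
\end{lemma}

\begin{proof}
Let $v=\sum\varphi_Wu_W$. The function $v-F$ is $O(\delta)$ and has bounded support, and by Caccioppoli's inequality it has finite energy. So $h=v-u\in Y_0^{1,2}(\om)$. Writing $v-u_W=\sum_{W'}\varphi_{W'}(u_{W'}-u_W)$ and using Caccioppoli's inequality again, we obtain
$$\sup_{B_W}|v-u_W|\le a_W\delta_W,\qquad\Big(\fint_{2W}|\nabla(v-u_W)|^2\Big)^{1/2}\lec a_W.$$

Fix a Whitney cube $V$ and let $w\in Y^{1,2}_0(\om)$ solve $L^*w=1_{B_V}\operatorname{sign}h$. By \eqref{pot} and the inequalities of Harnack and Caccioppoli,
$$\Big(\fint_{2W}|\nabla(\varphi_Ww)|^2\Big)^{1/2}\lec\delta_W^{-1}\delta_V^2\,\omega^{x_W}(\Delta_V^*).$$
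(If $3W$ meets $B_V$, the term coming from $L^*w$ is absorbed, because then $\delta_W\approx\delta_V$ and $\omega^{x_W}(\Delta_V^*)\gtrsim1$.) Let $\nu=\sum_Wa_W\delta_W^n\,\omega^{x_W}$. Since $u$ and $u_W$ are solutions,
$$\int_{B_V}|h|=\int A\nabla v\cdot\nabla w=\sum_W\int A\nabla(v-u_W)\cdot\nabla(\varphi_Ww)\lec\delta_V^2\,\nu(\Delta_V^*).$$
Hardy's inequality justifies the splitting.

If $w_\varphi$ is the $L^*$-solution with data $0\le\varphi\in C_c(E)$, then
$$\int\varphi\,d\nu=\sum_Wa_W\delta_W^n\,w_\varphi(x_W)\lec\int\mathfrak a\,\NN w_\varphi\,d\sigma\lec\|\mathfrak a\|_{L^p(\sigma)}\|\varphi\|_{L^{p'}(\sigma)}.$$
Thus $\|d\nu/d\sigma\|_{L^p(\sigma)}\lec\|\mathfrak a\|_{L^p(\sigma)}$, and we may take $\Theta=\M(d\nu/d\sigma+\mathfrak a)$.
\end{proof}

\begin{corollary}\label{one}
Let $F$ be $1$-Lipschitz, tame, and supported in $B(\xi,R)$ with $\xi\in E$. Let $u$ be the solution with data $F|_E$. Then $\sup_W|u-F|\lec\delta_W(1+\inf_{\Delta_W}\Theta)$ for all $W$, where $\|\Theta\|_{L^p(\sigma)}\lec R^{n/p}$.
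\end{corollary}

\begin{proof}
Take $u_W=v$ if $B_W\cap\Sigma=\varnothing$, and $u_W=F(x_W)$ otherwise. Then $a_W\lec1$, and $a_W=0$ outside a Carleson family of cubes contained in $B(\xi,CR)$. For $\varphi\ge0$, \eqref{emb} gives $\int\mathfrak a\varphi\,d\sigma\lec\int_{B(\xi,CR)}\M\varphi\,d\sigma$. Hence $\|\mathfrak a\|_{L^p(\sigma)}\lec R^{n/p}$. Apply Lemma \ref{corr}, and then Moser's estimate to $u-u_W$.
\end{proof}

\begin{proposition}\label{main}
If $(D^{L^*}_{p'})$ is solvable and all $1$-Lipschitz functions are tame with a uniform constant, then $(R^L_p)$ is solvable.
\end{proposition}

\begin{proof}
Let $f$ be Lipschitz with compact support and not constant, and let $g\in L^p(\sigma)$ be a Haj\l asz gradient of $f$. We may assume that $g\le\operatorname{Lip}(f)$. We use Haj\l asz's Lipschitz truncation \cite{Ha}. Telescoping the inequality $\fint_B|f-\fint_Bf|\,d\sigma\lec r(B)\fint_Bg\,d\sigma$ gives
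$$\Big|f(z)-\fint_Bf\,d\sigma\Big|\lec r(B)\,\M g(z)\qquad(z\in E\cap B)$$
for balls $B$ centered on $E$. So $f$ is $C2^k$-Lipschitz on the closed set $K_k=\{\M g\le2^k\}$, and $K_k=E$ for large $k$.

When $K_k\neq\varnothing$, let $F_k$ be a $C2^k$-Lipschitz extension of $f|_{K_k}$. If $E$ is unbounded and $f$ is supported in $B(\xi_0,R)$, $\xi_0\in E$, the same inequalities for $B=B(\xi_0,CR)$ give $|f|\lec2^kR$ on $K_k$. In this case we choose $F_k$ to vanish outside $B(\xi_0,2R)$. By hypothesis there are uniformly thin sets $\Sigma_k$ and solutions $v_k$ in $\om\setminus\Sigma_k$ with $|v_k-F_k|\lec2^k\delta$. When $E$ is unbounded, we take $v_k=0$ outside $B(\xi_0,2R)$.

The sets $O_k=\{X\in\om:\dist(X,K_k)<10\delta(X)\}$ increase to $\om$, and $\om\cap\partial O_k$ is thin. Let $k(W)$ be the least $k$ with $x_W\in O_k$. It exists because $\M g$ is bounded below on bounded sets. By minimality,
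\begin{equation}\label{low}
\M g>2^{k(W)-1}\quad\text{on }\Delta_W.
\end{equation}
With $k=k(W)$, put $u_W=v_k$ if $B_W\cap\Sigma_k=\varnothing$, and $u_W=F_k(x_W)$ otherwise. Let $F$ be a compactly supported Lipschitz extension of $f$. The hypotheses of Lemma \ref{corr} hold, because $k(W)$ is bounded above and $F_k=F$ at a point within $10\delta_W$ of $x_W$.

Let $\mathcal F_k$ be the Carleson family of cubes having a neighbor $W'$ such that $B_{W'}$ meets $\Sigma_k\cup\partial O_{k-1}$. Suppose that $W\sim W'$ and $k(W')\le k(W)=k$. The functions $F_k$ and $F_{k(W')}$ agree at a point within $C\delta_W$ of $W$, so $|u_W-u_{W'}|\lec2^k\delta_W$ on $B_W\cap B_{W'}$. If $W\notin\mathcal F_k$, then $k(W')=k$ and this difference vanishes. For $\varphi\ge0$, it follows from \eqref{emb} and \eqref{low} that
\begin{align*}
\int\mathfrak a\varphi\,d\sigma&\lec\sum_k2^k\sum_{W\in\mathcal F_k,\ k(W)=k}\delta_W^n\inf_{\Delta_W}\M\varphi\\
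&\lec\sum_k2^k\int_{\{\M g>2^{k-1}\}}\M\varphi\,d\sigma\lec\int\M g\,\M\varphi\,d\sigma.
\end{align*}
Hence $\|\mathfrak a\|_{L^p(\sigma)}\lec\|g\|_{L^p(\sigma)}$.

Finally, if $X\in\gamma(\xi)\cap W$, then $\xi\in\Delta^*_W$. By interior estimates, Lemma \ref{corr} and \eqref{low},
\begin{align*}
\Big(\fint_{B(X,\delta(X)/4)}|\nabla u|^2\Big)^{1/2}&\lec\delta_W^{-1}\fint_{B_W}|u-F_{k(W)}(x_W)|\\
&\lec\Theta(\xi)+2^{k(W)}\lec\Theta(\xi)+\M\M g(\xi).
\end{align*}
This proves \eqref{R}.
\end{proof}

\section{The one-sided Rellich inequality in the half-space}\label{s4}

In this section $\om=\R^{n+1}_+$, $X=(x,t)$, and $E$ is identified with $\R^n$.

\begin{proposition}\label{half}
Suppose that $(D^{L^*}_{q'})$ is solvable for some $1<q<\infty$ and that $x_1,\dots,x_n$ are tame. Then all $1$-Lipschitz functions are tame, with a uniform constant.
\end{proposition}

Fix a $1$-Lipschitz function $F$. By Lemma \ref{big}, translation and scaling, it suffices to find a compact set $K\subset\{|x|\le1\}$ with $|K|\gtrsim1$, and a solution $v$ with $|v-F|\lec t$ in
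$$O(K)=\{X:\dist(X,K)/10<t<2\}.$$

Let $\vartheta\ge0$ be smooth, radial and supported in the unit ball of $\R^n$, with $\vartheta(0)>0$ and $\int\vartheta=1$. With the notation $\vartheta_t=t^{-n}\vartheta(\cdot/t)$, set $P_tm=\vartheta_t*m$ and $Q_tm=(x\vartheta)_t*m$. Then
\begin{equation}\label{PQ}
\partial_tP_tm+\dv_xQ_tm=0.
\end{equation}
Define
$$\beta_W(m)=\sup_{(x,t)\in W}\big(|Q_tm|+t|\nabla P_tm|\big),\qquad\mathfrak Sm=\Big(\sum_W\beta_W(m)^21_{\Delta_W}\Big)^{1/2}.$$
The kernels involved have mean zero. By the Sobolev embedding on each $W$, the function $\mathfrak Sm$ is dominated by finitely many classical area functions. So $\mathfrak S$ is bounded in $L^s(\R^n)$ for $1<s<\infty$.

\subsection{A good sawtooth}
Let $R$ be a large dimensional constant. For $1\le j\le n$, let $F_j$ be the median of $x_j$ and $\pm(2R-|X|_\infty)_+$. This function is piecewise affine and compactly supported, and it equals $x_j$ in $B(0,R)$. Affine functions are tame, since $t$ is tame with $v=0$. As hyperplanes are thin, $F_j$ is tame. Let $U_j$ be the solution with data $F_j$, and let $h_j=U_j-x_j$. Put also
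$$Y_0=(0,100R),\qquad U_0=h_0=G(\cdot,Y_0),\qquad J_j=A\nabla U_j\quad(0\le j\le n).$$
By Corollary \ref{one} for $j\ge1$, and by \eqref{cfms} and \eqref{rh} for $j=0$, there is $\Theta_0\geq0$ with $\|\Theta_0\|_{q}\lec1$ and
$$\sup_W|h_j|\lec\delta_W\inf_{\Delta_W}\Theta_0\qquad(W\subset B(0,R)).$$

Let $\Theta=1+\M\Theta_0$ and $\Pi(z,r)=\{|x-z|<r,\ 0<t<r\}$. If $|z|+r\le R/10$, summing over Whitney cubes gives $\fint_{\Pi(z,4r)}|h_j|\lec r\Theta(z)$. The boundary estimates of Moser and Caccioppoli then give
\begin{equation}\label{box}
\Big(\fint_{\Pi(z,r)}|J_j|^2\Big)^{1/2}\lec\Theta(z).
\end{equation}

The fields $J_j$ are divergence free in $\om\cap B(0,R)$. Their boundary fluxes are the distributions $m_j$ defined by
$$\langle m_j,\zeta(\cdot,0)\rangle=-\int_\om J_j\cdot\nabla\zeta,\qquad\zeta\in C_c^\infty(B(0,R)).$$
In particular $m_0=d\omega^{Y_0}/dx$. Taking $\zeta$ to be the kernel of $P_t$ or $Q_t$ times a vertical cutoff, we get
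\begin{equation}\label{flux}
|P_tm_j(x)|+|Q_tm_j(x)|\lec\fint_{\Pi(x,t)}|J_j|\qquad(|x|+t\le R/10).
\end{equation}
By \eqref{box}, $m_j$ is therefore a function on $\{|x|<R/20\}$, with $L^q$ norm $\lec1$. We redefine $m_j$ as zero outside this ball. As $R$ is large, this affects none of the convolutions below.

Let $\mathcal B$ be the set of points $z$ with $|z|<R/20$ at which one of the following holds:
\begin{itemize}
\item $\Theta(z)>\lambda$, or $\mathfrak Sm_j(z)>\lambda$ for some $j$;
\item $\omega^{Y_0}(B(z,r))<r^n/\lambda$ for some $r\le R$.
\end{itemize}
By Besicovitch's theorem, the points of the second kind have $\omega^{Y_0}$-measure $\lec1/\lambda$. Since $\omega^{Y_0}$ is locally in $A_\infty$, we have $|\mathcal B|\to0$ uniformly as $\lambda\to\infty$. Put
$$K_0=\{|z|\le1:\M1_{\mathcal B}(z)\le\tau\},\qquad S_\Lambda=\{(x,t):\dist(x,K_0)\le\Lambda t,\ 0<t\le\Lambda\}.$$
Choose the dimensional constant $\tau$ so small that $|\Delta_W\setminus\mathcal B|\ge|\Delta_W|/2$ whenever $W$ meets $S_{120}$. Then fix $\lambda$ so large that $|K_0|\gtrsim1$.

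In the half-space $\omega^{Y_0}$ is locally doubling and $U_0(x,t)\approx t^{1-n}\omega^{Y_0}(B(x,t))$; see \cite{Ke}. Using a point of $\Delta_W\setminus\mathcal B$, we obtain, on each cube $W$ meeting $S_{120}$,
\begin{equation}\label{good}
|h_j|\lec t,\quad U_0\approx t,\quad|P_tm_j|\lec1,\quad P_tm_0\approx1,\quad\fint_{\Pi(\xi_W,4\delta_W)}|J_j|^2\lec1.
\end{equation}
Let $f=F(\cdot,0)$. We integrate $(\mathfrak Sm_j)^2$ over the complement of $\mathcal B$, and apply the $L^2$ bound for $\mathfrak S$ to $\partial_if$ restricted to a large ball. This gives
\begin{equation}\label{sq}
\sum_{W\cap S_{120}\ne\varnothing}\delta_W^n\big(\beta_W(m_j)^2+\beta_W(\partial_if)^2\big)\lec1.
\end{equation}

Fix a smooth function $\eta$ with $0\le\eta\le1$, $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. For $\Lambda\in\{30,60\}$ and $0<\ve<1$, set
$$\psi_\Lambda=\eta\Big(\frac{\dist(x,K_0)}{\Lambda t}\Big)\,\eta\Big(\frac t\Lambda\Big),\qquad\psi_{\Lambda,\ve}=\psi_\Lambda\cdot(1-\eta(t/\ve)).$$
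Then $\psi_\Lambda=1$ on $S_\Lambda$ and $\psi_\Lambda=0$ outside $S_{2\Lambda}$. Moreover $|\nabla\psi_{\Lambda,\ve}|\lec1/t$, and by Lemma \ref{thin}(a), uniformly in $\ve$,
\begin{equation}\label{cut}
\sum_{W\cap\operatorname{supp}\nabla\psi_{\Lambda,\ve}\ne\varnothing}\delta_W^n\lec1.
\end{equation}

\subsection{The main estimate}
Let $\widetilde f(x,t)=P_tf(x)$, so that $|\widetilde f-F|\lec t$ and $|\nabla\widetilde f|\lec1$.

\begin{lemma}\label{rellich}
Let $w\in Y_0^{1,2}(\om)$ solve $L^*w=\rho$, where $\rho$ is bounded and compactly supported in $\om$. If $|w|\lec1$ and $\int t|\rho|\lec1$, then
$$\Big|\int\psi_{30}\,A\nabla\widetilde f\cdot\nabla w\Big|\lec1.$$
\end{lemma}

\begin{proof}
\emph{Step 1: a square function bound.} We use the Green function as a weight, as in \cite{DJK}. Let $\psi=\psi_{60,\ve}$ and test the equation with $\psi^2wU_0$:
$$\int\psi^2U_0\,A\nabla w\cdot\nabla w=\int\rho\psi^2wU_0-\int\psi^2w\,J_0\cdot\nabla w-2\int\psi wU_0\,A\nabla\psi\cdot\nabla w.$$
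The first integral on the right is $O(1)$ by \eqref{good}. Since $J_0$ is divergence free, the second integral equals $-\int\psi w^2J_0\cdot\nabla\psi$, which is $O(1)$ by \eqref{good} and \eqref{cut}. The third is absorbed by Cauchy's inequality, as $\int t|\nabla\psi|^2\lec1$. Letting $\ve\to0$, we get $\int_{S_{60}}t|\nabla w|^2\lec1$.

Call a field $H$ \emph{negligible} if it vanishes outside $S_{60}$ and $\int|H|^2/t\lec1$. For such a field, $\int H\cdot\nabla w=O(1)$. Call a Lipschitz function $a$ a \emph{multiplier} if its support is a compact subset of $S_{60}$ and
$$\|a\|_\infty+\sum_W\delta_W^{n+2}\|\nabla a\|_{L^\infty(W)}^2\lec1.$$
By \eqref{cut}, $\psi_{30,\ve}$ is a multiplier. By \eqref{good} and \eqref{sq}, the product of a multiplier with $P_tm_j$, $1/P_tm_0$ or $P_t\partial_if$ is again a multiplier. In the next three steps $a$ is any multiplier.

\smallskip
\emph{Step 2: functions that vanish on the boundary.} For $0\le j\le n$,
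\begin{equation}\label{st2}
\int a\,A\nabla h_j\cdot\nabla w=\int\rho\,ah_j-\int h_j\,A\nabla a\cdot\nabla w=O(1),
\end{equation}
because $|h_j|\lec t$ and so $h_jA\nabla a$ is negligible.

\smallskip
\emph{Step 3: only the flux matters.} We claim that, for $0\le j\le n$,
\begin{equation}\label{st3}
\int a\,J_j\cdot\nabla w=\int a\,P_tm_j\,\partial_tw+O(1).
\end{equation}
By \eqref{PQ}, the field $(Q_tm_j,P_tm_j)$ is divergence free, and its boundary flux is $m_j$. Write
$$J_j-(Q_tm_j,P_tm_j)=(Z',Z_{n+1})=Z.$$
Then $\int_\om Z\cdot\nabla\zeta=0$ for all $\zeta\in C_c^\infty(B(0,R/20))$, even if $\zeta$ does not vanish at $t=0$. Let $\Phi(x,t)=\int_0^tZ'(x,s)\,ds$. Taking $\zeta(x,t)=\int_t^\infty\varphi(x,s)\,ds$ for $t\ge0$, with $\varphi$ a test function in $\om$, we see that
$$\partial_t\Phi=Z',\qquad-\dv_x\Phi=Z_{n+1}$$
near $S_{120}$.

We next bound $\Phi$. Let $W$ meet $S_{60}$, let $I$ be its projection on $\R^n$, and let $\Pi=\Pi(\xi_W,4\delta_W)$. By \eqref{flux} and Jensen's inequality, $\|Q_sm_j\|_{L^2(I)}\lec s^{-1/2}\|J_j\|_{L^2(\Pi)}$ for $s\le\max_Wt$. So, at the heights $t$ of $W$,
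$$\|\Phi(\cdot,t)\|_{L^2(I)}\le\int_0^t\big(\|J_j(\cdot,s)\|_{L^2(I)}+\|Q_sm_j\|_{L^2(I)}\big)\,ds\lec t^{1/2}\|J_j\|_{L^2(\Pi)}.$$
By \eqref{good}, this gives $\fint_W|\Phi|^2\lec\delta_W^2$. Integrating by parts,
$$\int a\,Z\cdot\nabla w=\int\Phi\cdot\big(\partial_tw\,\nabla_xa-\partial_ta\,\nabla_xw\big).$$
Indeed, the second derivatives cancel when $w$ is smooth, and both sides are continuous in $w\in W^{1,2}_{\rm loc}(\om)$. Since
$$\int|\Phi|^2|\nabla a|^2\,t^{-1}\lec\sum_W\delta_W^{n+2}\|\nabla a\|^2_{L^\infty(W)}\lec1,$$
the right side is $O(1)$. Finally, $(aQ_tm_j,0)$ is negligible by \eqref{sq}. This proves \eqref{st3}.

\smallskip
\emph{Step 4: cancelling the flux.} Since $J_0=A\nabla h_0$, the estimates \eqref{st2} and \eqref{st3} give $\int a\,P_tm_0\,\partial_tw=O(1)$ for every multiplier $a$. We apply this to the multiplier $aP_tm_j/P_tm_0$ and use \eqref{st3} again. The result is $\int aJ_j\cdot\nabla w=O(1)$. As $Ae_j=J_j-A\nabla h_j$ for $j\geq1$, \eqref{st2} now gives
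\begin{equation}\label{st4}
\int a\,Ae_j\cdot\nabla w=O(1)\qquad(1\le j\le n).
\end{equation}

\smallskip
\emph{Step 5: conclusion.} We have
$$\psi_{30,\ve}\,A\nabla\widetilde f=\sum_{j=1}^n(\psi_{30,\ve}P_t\partial_jf)\,Ae_j+\psi_{30,\ve}\,\partial_tP_tf\,Ae_{n+1}.$$
The sum is handled by \eqref{st4}. By \eqref{PQ}, $|\partial_tP_tf|\le\sum_i|Q_t\partial_if|$, so the last term is negligible by \eqref{sq}. Now let $\ve\to0$, using that $\nabla w\in L^2(\om)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
Let $h\in Y^{1,2}_0(\om)$ satisfy $\int A\nabla h\cdot\nabla\zeta=-\int\psi_{30}A\nabla\widetilde f\cdot\nabla\zeta$ for all $\zeta\in Y_0^{1,2}(\om)$. Then $v=\widetilde f+h$ is a solution in the interior of $S_{30}$. This interior contains $B_W$ whenever $W$ meets $O(K_0)$.

Let $\mathcal F$ consist of the cubes $W$ that meet $O(K_0)$ and satisfy $\fint_{B_W}|h|>\Lambda\delta_W$. Take a finite subfamily $\mathcal F'$ for which the balls $E\cap B(\xi_W,11\delta_W)$ are disjoint. Let $w\in Y_0^{1,2}(\om)$ solve
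$$L^*w=\rho=(\operatorname{sign}h)\sum_{W\in\mathcal F'}\delta_W^{-2}1_{B_W}.$$
By \eqref{pot}, $|w(Y)|\lec\sum_{\mathcal F'}\omega^Y(\Delta_W^*)\le1$. Also $\int t|\rho|\lec\sum_{\mathcal F'}\delta_W^n\lec1$. So Lemma \ref{rellich} gives
$$\Lambda\sum_{W\in\mathcal F'}\delta_W^n\lec\int\rho h=-\int\psi_{30}A\nabla\widetilde f\cdot\nabla w\lec1.$$
By Vitali's lemma, the set $E\cap\bigcup_{\mathcal F}B(\xi_W,11\delta_W)$ has measure $\lec1/\Lambda$. Let $K$ be its complement in $K_0$, with $\Lambda$ so large that $|K|\ge|K_0|/2$.

No cube meeting $O(K)$ belongs to $\mathcal F$. For such a cube, $\fint_{B_W}|v-F(x_W)|\lec\delta_W$, and Moser's estimate gives $|v-F|\lec t$ on $W$.
\end{proof}

\section{The corona decomposition and uniformly rectifiable boundaries}\label{s5}

\begin{proposition}\label{ur}
Suppose that $E$ is uniformly $n$-rectifiable, that $(D^{L^*}_{p'})$ is solvable for some $1<p<\infty$, and that the coordinate functions are tame. Then all $1$-Lipschitz functions are tame, with a uniform constant.
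\end{proposition}

We use the David--Semmes lattice of $E$. Its cubes $Q$ have centers $x_Q$ and dyadic side lengths $\ell(Q)$. There is $C_0\geq1$ such that $\diam Q\le C_0\ell(Q)$, and such that for each $X\in\om$ some cube $Q(X)$ contains a point nearest to $X$ and has $\delta(X)/C_0\le\ell(Q(X))\le\delta(X)$.

We recall the bilateral form \cite[Lemma 2.2]{HMM} of the corona decomposition of David and Semmes. Given $\ve_0>0$ small and $\Lambda$ large, the lattice splits into a family of bad cubes and a collection of trees $\mathcal S$ with the following properties.
\begin{itemize}
\item Each $\mathcal S$ has a top cube $Q_{\mathcal S}$ containing its other cubes, and $\mathcal S$ contains every cube between $Q_{\mathcal S}$ and any of its members.
\item The bad cubes and the top cubes satisfy a Carleson packing condition.
\item For each $\mathcal S$ there is an $\ve_0$-Lipschitz graph $\Gamma$ such that, for $Q\in\mathcal S$, each point of $(E\cup\Gamma)\cap B(x_Q,\Lambda\ell(Q))$ is within $\ve_0\ell(Q)$ of both $E$ and $\Gamma$.
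\end{itemize}
We take $\ve_0=10^{-3}$ and $\Lambda=10^4C_0$.

\begin{proof}[Proof of Proposition \ref{ur}]
\emph{Step 1: reduction to one tree.} Put
$$R_{\mathcal S}=\ell(Q_{\mathcal S}),\quad d_{\mathcal S}(X)=\inf_{Q\in\mathcal S}\big(\ell(Q)+\dist(X,Q)\big),\quad O_{\mathcal S}=O(d_{\mathcal S}/4,\,2C_0R_{\mathcal S}).$$
If $Q(X)\in\mathcal S$, then $X\in O_{\mathcal S}$. So the packing of the bad cubes shows that $\om\setminus\bigcup O_{\mathcal S}$ is thin.

If $\overline{O_{\mathcal S}}\cap\om$ meets $B(\xi,r)$, then $\mathcal S$ has a cube of side at most $5r$ within $6r$ of $\xi$. The trees with $R_{\mathcal S}\le5r$ contribute $O(r^n)$ to \eqref{pack}, by the packing of the top cubes. Each remaining tree contains a cube of side comparable to $r$ within $6r$ of $\xi$, so there are boundedly many of them. By Lemma \ref{glue}, it suffices to show that a $1$-Lipschitz function $F$ is uniformly tame on each $O_{\mathcal S}$.

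\smallskip
\emph{Step 2: Lipschitz subdomains.} Fix $\mathcal S$ and write $d=d_{\mathcal S}$ and $R=100C_0R_{\mathcal S}$. We claim that
\begin{equation}\label{flat}
|\dist(X,E)-\dist(X,\Gamma)|\le2\ve_0d(X)\qquad\text{if }d(X)\le4R.
\end{equation}
If $d(X)=0$, both distances vanish. Otherwise choose $Q\in\mathcal S$ with $\ell(Q)+\dist(X,Q)\le2d(X)$, and replace it by its largest ancestor in $\mathcal S$ of side at most $2d(X)$. Then $\ell(Q)\ge d(X)/(400C_0)$. So the points of $E$ and $\Gamma$ nearest to $X$ lie in $B(x_Q,\Lambda\ell(Q))$, and \eqref{flat} follows.

After a rotation, $\Gamma=\{x_{n+1}=\phi(x)\}$. Let $t=x_{n+1}-\phi(x)$, let $x_0\in\R^n$ be the projection of $x_{Q_{\mathcal S}}$, and define
$$\varrho(x)=10\ve_0\,d(x,\phi(x)),\qquad D^\pm=\{|x-x_0|<R,\ \varrho(x)<\pm t<R\}.$$
Since $d\le3R$ on the closures of these sets, they are Lipschitz domains of uniform character. On $D^\pm$ we have $2\ve_0d\le|t|/4$. By \eqref{flat}, $\dist(\cdot,E)$ and $\dist(\cdot,\Gamma)$ therefore agree there within a factor $2$. In particular each of $D^\pm$ is either contained in $\om$ or disjoint from it.

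On $O_{\mathcal S}$ we have $d<4\delta$. So \eqref{flat} gives $\delta/2\le|t|\le2\delta$, and then $\varrho(x)\le90\ve_0|t|$. Hence $O_{\mathcal S}\subset D^+\cup D^-$. By symmetry, it suffices to prove that $F$ is uniformly tame on $D=D^+$ when $D\subset\om$.

\smallskip
\emph{Step 3: an auxiliary operator.} In $\om'=\{t>0\}$, let $A'=A$ on $D$ and $A'=I$ elsewhere. Linear functions are tame for $L'$ in $\om'$. Indeed, we use the given solutions in $D$ and the linear function itself outside $\overline D$, and $\om'\cap\partial D$ is thin by Lemma \ref{thin}(b).

Let $Y\in\om'\setminus D$ have coordinates $(x,t)$. There is $z\in\Gamma$ with $|z-Y|\lec t$ and $B(z,t/4)\cap D=\varnothing$, as the following cases show.
\begin{itemize}
\item If $t\le\varrho(x)$, take $z$ over $x$.
\item If $|x-x_0|\ge R$, take $z$ over the point obtained by moving $x$ a distance $t$ directly away from $x_0$.
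\item Otherwise $t\ge R$, and we take $z$ over any point at distance $2t$ from $x_0$.
\end{itemize}
In $\om'\cap B(z,t/4)$ the operator $L'$ is the Laplacian. So Dahlberg's theorem (see \cite{Ke}), the maximum principle and a Harnack chain show that $Y$ is good. By Lemma \ref{transfer}, all points of $\om'$ are good. Hence the $L^{q'}$ Dirichlet problem for $L'^*$ is solvable for some $q$, with uniform constants.

The bi-Lipschitz map $(x,x_{n+1})\mapsto(x,t)$ takes $\om'$ to the half-space and $L'$ to an elliptic operator, and it preserves $x_1,\dots,x_n$. By Proposition \ref{half}, $F$ is tame for $L'$ in $\om'$. Since $L'=L$ and $\delta'\approx\delta$ in $D$, it is uniformly tame on $D$ for $L$ in $\om$.
\end{proof}

\section{Removing the corkscrew condition}\label{s6}

In this section $L=-\Delta$. We use the following theorem of Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, proved also by Mourgoglou and Tolsa \cite{MT2}; see \cite[Theorem 1.3]{AHMMT}. \emph{If an open set, not necessarily connected, has corkscrews and $n$-AD-regular boundary, and its harmonic measure is weak-$A_\infty$, then its boundary is uniformly $n$-rectifiable.}

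\begin{proposition}\label{lap}
If $(D_{p'})$ is solvable in $\om$, then all $1$-Lipschitz functions are tame, with a uniform constant.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{big} at a point $X_0\in\om$. By scaling, assume that $\delta(X_0)=1$. Let $\xi_0\in E$ be a nearest point, and write $\omega=\omega^{X_0}$ and $G=G(\cdot,X_0)$.

\smallskip
\emph{Step 1: a big piece with corkscrews.} Consider the points $\xi\in E\cap B(\xi_0,2)$ such that
\begin{equation}\label{dens}
\lambda^{-1}r^n\le\omega(B(\xi,r))\le\lambda r^n\qquad(0<r\le1).
\end{equation}
By Besicovitch's theorem and AD-regularity, the lower bound fails on a set of $\omega$-measure $\lec1/\lambda$. The upper bound fails on a set of $\sigma$-measure $\lec1/\lambda$, which by \eqref{rh} has $\omega$-measure $\lec\lambda^{-1/p'}$. In view of \eqref{bou}, we can fix $\lambda$ so that \eqref{dens} holds on a compact set $K\subset E\cap B(\xi_0,2)$ with $\omega(K)\gtrsim1$. By \eqref{rh}, $\sigma(K)\gtrsim1$.

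We now find corkscrew points as in \cite{HLMN}. Let $\xi\in K$ and $r\le1/10$. By \eqref{cfms} and \eqref{dens}, $G\lec\lambda r$ in $\om\cap B(\xi,2r)$, and $G(Y)\gtrsim r/\lambda$ at some $Y\in\om\cap B(\xi,r)$. By \eqref{hol},
\begin{equation}\label{cork}
\text{there is }Y\in\om\cap B(\xi,r)\text{ with }\delta(Y)\ge c_0r.
\end{equation}

\smallskip
\emph{Step 2: an auxiliary open set.} Let $d=\dist(\cdot,K)$ and $\kappa=\min(c_0,1)/100$. Among the maximal closed dyadic cubes $I$ with $\diam I\le\kappa\dist(I,K)/4$, let $\mathcal I$ be the family of those meeting $E$. Define
$$\om_1=\om\setminus\bigcup_{I\in\mathcal I}I,\qquad\om'=\om_1\cup\bigcup_{I\in\mathcal I}\operatorname{int}I,\qquad E'=K\cup\bigcup_{I\in\mathcal I}\partial I,$$
and put $\delta'=\dist(\cdot,E')$ and $D=\{Y\in\om:\delta(Y)>\kappa d(Y)\}$.

We have $E\subset K\cup\bigcup I$, and each point $z\in\bigcup I$ is within $\kappa d(z)/4$ of $E$. It follows that $\partial\om'\subset E'$, that $D\subset\om_1$, that $\delta'\le\delta$ in $\om_1$, and that $\delta\le\delta'+\kappa d/2$. Thus
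\begin{equation}\label{comp}
\delta'\le\delta\le2\delta'\ \text{ in }D,\qquad\delta'\le\kappa d\ \text{ in }\om'\setminus D.
\end{equation}
The points in \eqref{cork} belong to $D$, so $K\subset\partial\om'$ and $\partial\om'=E'$. Also $\diam E'\approx\diam E$, and $\om'$ is bounded if $\om$ is.

\emph{The set $E'$ is $n$-AD-regular.} Let $z\in E'$ and $r\le\diam E'$. The cubes $2I$ have bounded overlap, and $\HH^n(\partial I)\approx\sigma(2I)$ for $I\in\mathcal I$. So the cubes of diameter at most $r$ contribute $O(r^n)$ to $\HH^n(E'\cap B(z,r))$. Boundedly many larger cubes meet $B(z,r)$, and each contributes $O(r^n)$. This gives the upper bound.

The lower bound is clear if a cube of $\mathcal I$ of diameter at least $r/10$ meets $B(z,r/2)$, since its boundary then meets this ball too. Otherwise $\dist(z,E)\le r/10$, so $\sigma(B(z,r/2))\gtrsim r^n$. The set $E\cap B(z,r/2)$ is covered by $K$ and by cubes $I\subset B(z,r)$. As $\sigma(I)\lec\HH^n(\partial I)$, the lower bound follows.

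\emph{The set $\om'$ has corkscrews.} Let $z$ and $r$ be as above. If $d(z)\ge r/2$, then $z$ lies on the boundary of a cube of $\mathcal I$ of side $\gtrsim r$, and we use its interior. Otherwise $B(\xi,r/2)\subset B(z,r)$ for some $\xi\in K$. If $r\le C_1$, use \eqref{cork} at radius $\min(r/4,1/10)$ together with \eqref{comp}. If $r>C_1$ and $C_1$ is large, AD-regularity gives a point of $E\cap B(\xi,r/4)$ at distance $\gtrsim r$ from $K$. We use the cube of $\mathcal I$ containing it.

\smallskip
\emph{Step 3: harmonic measure in $\om'$.} Let $Y\in\om'\setminus D$. By \eqref{comp}, the ball $B(Y,10\delta'(Y))$ misses $K$, and the cubes of $\mathcal I$ that meet it have side $\gtrsim\delta'(Y)$. Inside this ball, $E'$ is therefore a union of faces of a dyadic grid whose mesh is a small constant multiple of $\delta'(Y)$.

Start from a grid cube containing $Y$. A bounded number of steps across faces, inside $B(Y,2\delta'(Y))$, takes us across the boundary of a cube of $\mathcal I$. Stop just before the first face contained in $E'$. This gives a Harnack chain in $\om'$ from $Y$ to the center of a grid cube that has its interior in $\om'$ and a face in $E'$. Comparing with harmonic measure in this cube, we see that $Y$ is good.

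By Lemma \ref{transfer}, all points of $\om'$ are good. So harmonic measure in $\om'$ is weak-$A_\infty$, and $(D_{q'})$ is solvable there for some $q$. By the theorem quoted above, $E'$ is uniformly $n$-rectifiable. All constants are independent of $X_0$.

\smallskip
\emph{Step 4: conclusion.} The coordinate functions are harmonic, and hence tame. By Proposition \ref{ur}, every $1$-Lipschitz function $F$ is uniformly tame in $\om'$. The bounded open set $O_{X_0}=\{Y\in\om:d(Y)/10<\delta(Y)<2\}$ lies in $D$, where $\delta\approx\delta'$. So $F$ is uniformly tame on $O_{X_0}$ relative to $\om$, and Lemma \ref{big} applies.
\end{proof}

\section{From the regularity problem to the Dirichlet problem}\label{s7}

The next result is proved in \cite{MT} for the Laplacian in bounded domains, and for general $L$ in corkscrew sets. We follow the argument of \cite[Section 9 and Appendix A]{MT}, in order to show that it works in our setting.

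\begin{proposition}\label{conv}
If $(R^L_p)$ is solvable, then so is $(D^{L^*}_{p'})$.
\end{proposition}

\begin{proof}
Let $\xi\in E$ and $r\le\diam E$. Let $u$ be the solution with Lipschitz data $f$, where $1_{B(\xi,2r)}\le f\le1_{B(\xi,3r)}$ and $\operatorname{Lip}(f)\le1/r$. Then $r^{-1}1_{B(\xi,3r)}$ is a Haj\l asz gradient of $f$, so $\|\wN(\nabla u)\|_{L^p(\sigma)}\lec r^{n/p-1}$.

Extend $A$ by the identity. Comparison with the fundamental solution gives $u(X)\lec(r/|X-\xi|)^{n-1}$. So $1-u\ge1/2$ outside $B(\xi,C_1r)$, for a large $C_1$. Let $Y\in\om\setminus B(\xi,4C_1r)$ and $\mu=r^{1-n}\omega^Y(B(\xi,4C_1r))$. By \eqref{cfms} and the maximum principle, $G(\cdot,Y)\lec\mu(1-u)$ in $\om\cap B(\xi,C_1r)$.

For $z\in E\cap B(\xi,r)$ and $s<r/10$, we use \eqref{cfms} and Lemma \ref{osc} with $F=1$ to get
$$\omega^Y(B(z,s))\lec\mu\int_{B(z,28s)}\wN(\nabla u)\,d\sigma.$$
Hence $\omega^Y$ has a density $k^Y\lec\mu\,\wN(\nabla u)$ in $B(\xi,r)$, and
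$$\Big(\fint_{B(\xi,r)}(k^Y)^p\,d\sigma\Big)^{1/p}\lec r^{-n}\omega^Y(B(\xi,Cr))\qquad(Y\in\om\setminus B(\xi,Cr)).$$
By Gehring's lemma, the same estimate holds with some exponent $q>p$ and a larger $C$.

Now let $X\in\gamma(\xi)$. For $i\ge0$, cover $E\cap\{2^i\delta(X)\le|z-X|<2^{i+1}\delta(X)\}$ by boundedly many balls centered on $E$ of radius $c2^i\delta(X)$. Here $c$ is so small that their $C$-fold dilates miss $B(X,2^{i-1}\delta(X))$. By \eqref{hol}, these dilates have $\omega^X$-measure $\lec2^{-i\alpha}$. H\"older's inequality gives
$$\int|\varphi|\,d\omega^X\lec\sum_{i\ge0}2^{-i\alpha}\,\M(|\varphi|^{q'})(\xi)^{1/q'}.$$
Since $q'<p'$, the maximal theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Combine Propositions \ref{lap}, \ref{main} and \ref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $(D^{L^*}_{p'})$ and \eqref{T} hold, then Lemma \ref{test} and Propositions \ref{ur} and \ref{main} give $(R^L_p)$. Conversely, $(R_p^L)$ implies $(D^{L^*}_{p'})$ by Proposition \ref{conv}. It also implies \eqref{T} by H\"older's inequality, because the data in \eqref{T} have the Haj\l asz gradient $C1_{B(\xi,2r)}$.
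\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The coordinate functions are solutions, and hence tame. So the first assertion follows from Propositions \ref{ur}, \ref{main} and \ref{conv}. In the half-space, $t$ is a positive solution that vanishes on the boundary. By the comparison principle \cite{Ke}, $G(\cdot,Y)/t$ is comparable to a constant in each boundary ball far from $Y$. Thus $k^Y$ satisfies a reverse H\"older inequality with exponent $\infty$. As in the last paragraph of the proof of Proposition \ref{conv}, $(D^{L^*}_{p'})$ is then solvable for all $1<p<\infty$.
\end{proof}

\section{A counterexample}\label{s8}

We prove Theorem \ref{thm3}. The construction uses a classical phenomenon: a function may have bounded pure second derivatives and an unbounded mixed derivative. Let $\eta$ be as in Section \ref{s4}, let $\ve_k=\ve k^{-1/2}$, and put
$$\Psi(x_1,t)=t\sum_{k\ge1}\ve_k2^{-k}\eta(2^kt)\sin(2^kx_1).$$
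Then
\begin{align*}
\partial_1^2\Psi&=-\sum_k\ve_k\,2^kt\,\eta(2^kt)\sin(2^kx_1),\\
\partial_t^2\Psi&=\sum_k\ve_k\big(2\eta'(2^kt)+2^kt\,\eta''(2^kt)\big)\sin(2^kx_1).
\end{align*}
The first series is dominated by a geometric sum, and the second has at most two nonzero terms. Both are $O(\ve)$, tend to $0$ uniformly as $t\to0$, and have gradient $O(\ve/t)$. So, after replacing $\ve$ by a small multiple of itself, the function
$$a=\frac{1-\partial_t^2\Psi}{1+\partial_1^2\Psi}$$
has the regularity and the bounds stated in the theorem. Let $A=\operatorname{diag}(a,1,\dots,1)$. Since $t$ is a solution, the proof of Corollary \ref{cor} shows that $(D^{L^*}_{p'})$ is solvable for all $1<p<\infty$.

The function $U=x_1+\partial_1\Psi$ is a solution, because
$$\partial_1(a\,\partial_1U)+\partial_t^2U=\partial_1(1-\partial_t^2\Psi)+\partial_t^2\partial_1\Psi=0.$$
It is continuous up to the boundary, where it equals $x_1$. At height $t=2^{-N}$,
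\begin{equation}\label{lac}
\frac{U-x_1}{t}=\sum_{k=1}^N\ve_k\cos(2^kx_1).
\end{equation}

Suppose that \eqref{T} holds, and let $u$ be the solution appearing there for $\xi=0$, $r=100$ and $j=1$. The solution $U-u$ vanishes on $E\cap B(0,100)$. By the comparison principle, $|U-u|\le Ct$ in $\om\cap B(0,10)$. For $|x|<5$ and $t<1$, Lemma \ref{osc} gives
$$|u(x,t)-x_1|\lec t+t^{1-n}\int_{B(x,14t)}\wN(\nabla u)\,d\sigma.$$
Integrating in $x$ and using \eqref{T}, we get $\int_{|x|<5}|u(x,t)-x_1|\,dx\lec t$. So the sums in \eqref{lac} are bounded in $L^1(-\pi,\pi)$.

However, the $L^1$ and $L^2$ norms of lacunary trigonometric polynomials are comparable, and $\sum\ve_k^2=\infty$. This contradiction shows that \eqref{T} fails. By Theorem \ref{thm2}, $(R^L_p)$ is solvable for no $1<p<\infty$. \qed

\begin{thebibliography}{AHMMT}

\bibitem[AGMT]{AGMT} J. Azzam, J. Garnett, M. Mourgoglou and X. Tolsa, \emph{Uniform rectifiability, elliptic measure, square functions, and $\ve$-approximability via an ACF monotonicity formula}, Int. Math. Res. Not. (2023).

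\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa, \emph{Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem}, Invent. Math. 222 (2020); arXiv:1907.07102.

\bibitem[BL]{BL} B. Bennewitz and J. L. Lewis, \emph{On weak reverse H\"older inequalities for nondoubling harmonic measures}, Complex Var. Theory Appl. 49 (2004).

\bibitem[DJK]{DJK} B. Dahlberg, D. Jerison and C. Kenig, \emph{Area integral estimates for elliptic differential operators with nonsmooth coefficients}, Ark. Mat. 22 (1984).

\bibitem[DHP]{DHP} M. Dindo\v s, S. Hofmann and J. Pipher, \emph{Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions}, J. Funct. Anal. (2023).

\bibitem[F]{F} J. Feneuil, \emph{An alternative proof of the $L^p$-regularity problem for Dahlberg--Kenig--Pipher operators on $\R^n_+$}, arXiv:2310.00645.

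\bibitem[G]{G} J. M. Gallegos, \emph{One-sided Rellich inequalities, Regularity problem and uniform rectifiability}, arXiv:2506.03431.

\bibitem[GMT]{GMT} J. M. Gallegos, M. Mourgoglou and X. Tolsa, \emph{Extrapolation of solvability of the regularity and the Poisson regularity problems in rough domains}, arXiv:2306.06185.

\bibitem[Ha]{Ha} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem[HKMP]{HKMP} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. 361 (2015).

\bibitem[HL]{HL} S. Hofmann and P. Le, \emph{BMO solvability and absolute continuity of harmonic measure}, J. Geom. Anal. 28 (2018).

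\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE 10 (2017).

\bibitem[HMM]{HMM} S. Hofmann, J. M. Martell and S. Mayboroda, \emph{Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions}, Duke Math. J. 165 (2016).

\bibitem[JKO]{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.

\bibitem[Ke]{Ke} C. Kenig, \emph{Harmonic analysis techniques for second order elliptic boundary value problems}, CBMS Regional Conference Series 83, Amer. Math. Soc., 1994.

\bibitem[KP]{KP} C. Kenig and J. Pipher, \emph{The Neumann problem for elliptic equations with non-smooth coefficients}, Invent. Math. 113 (1993).

\bibitem[Me]{Me} A. Merlo, \emph{On the WALA conjecture, Alberti representations and applications}, arXiv:2605.29804.

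\bibitem[MPT]{MPT} M. Mourgoglou, B. Poggi and X. Tolsa, \emph{Solvability of the Poisson--Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem}, J. Eur. Math. Soc. (2025); arXiv:2207.10554.

\bibitem[MT]{MT} M. Mourgoglou and X. Tolsa, \emph{The regularity problem for the Laplace equation in rough domains}, Duke Math. J. 173 (2024); arXiv:2110.02205.

\bibitem[MT2]{MT2} M. Mourgoglou and X. Tolsa, \emph{Harmonic measure and Riesz transform in uniform and general domains}, J. Reine Angew. Math. 758 (2020).

\bibitem[Sh]{Sh} Z. Shen, \emph{A relationship between the Dirichlet and regularity problems for elliptic equations}, Math. Res. Lett. 14 (2007).

\end{thebibliography}

\end{document}
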